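# Sharp dispersive and Strichartz estimates for the massless Dirac–Coulomb equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the modified wave operators of the massless Dirac–Coulomb operator are bounded on $L^p$ in the optimal range of $p\in(1,\infty)$. This holds in every dimension $d\ge2$ and for every coupling up to and including the critical one. It yields $L^{p'}\to L^p$ decay at the free rate, and determines exactly which free Strichartz estimates survive, with no loss of angular derivatives. For positive mass we prove lossless Strichartz estimates, globally in time away from the thresholds and locally in time for all data.

## 1. Introduction

Let $d\ge2$, and let $\alpha_1,\dots,\alpha_d,\beta$ be anticommuting Hermitian $N\times N$ matrices with square $1$. On $L^2(\mathbb R^d;\mathbb C^N)$ consider
$$D_\nu=-i\alpha\cdot\nabla-\frac{\nu}{|x|},\qquad 0<|\nu|\le\kappa_0:=\frac{d-1}2,$$
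with its distinguished self-adjoint realization (§2). Put
$$\gamma_0=\sqrt{\kappa_0^2-\nu^2},\qquad \delta=\kappa_0-\gamma_0,\qquad p_\nu=d/\delta .$$
For $d=3$, $p_\nu=3/(1-\sqrt{1-\nu^2})$.

Does $e^{-itD_\nu}$ satisfy the dispersive and Strichartz estimates of the free equation? The potential is both scaling critical and long range. To my knowledge the question has been open for every $\nu\neq0$, however small.

### Previous results

- Cacciafesta and Séré [3] proved local smoothing for $d=2,3$. Their estimates exclude the endpoint needed for a perturbative proof of Strichartz estimates.
- Cacciafesta, Séré and Zhang [4], and then Danesi [7], proved estimates in the angularly averaged norms $L^q_tL^p_rL^2_\omega$. For general data, [7] assumes $|\nu|<\sqrt{15}/4$ if $d=3$ and $|\nu|<\sqrt2/3$ if $d=2$. Passing to $L^q_tL^p_x$ costs $(d-1)(\frac12-\frac1p)$ angular derivatives.
- For positive mass, Cacciafesta, Danesi and Séré [5] proved angularly averaged estimates for $d=3$, repulsive coupling $-\sqrt{15}/4<\nu<0$, and positive energies.
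- Xiong, Yao and Zhang [19] recently proved Strichartz estimates for the scalar operator $\sqrt{-\Delta}+a/|x|$ on $\mathbb R^3$ with subcritical coupling. They note that their result does not settle the Dirac problem, which is highlighted in [15, Remark 1.14].

### New results

Write $\|f\|_{\dot H^{s,p}}=\||\nabla|^sf\|_p$. Estimates are stated for $L^2$ data and extend by density. The Dollard wave operators are
$$\Omega_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itD_\nu}e^{-itD_0}|t|^{\pm i\nu}.$$
They are unitary and satisfy $D_\nu=\Omega_\pm D_0\Omega_\pm^*$ (§4).

**Theorem 1.** *Let $1<p<\infty$. The operators $\Omega_\pm$ are bounded on $\dot H^{s,p}$ if $\delta<\frac dp-s<d$. Their adjoints are bounded on $\dot H^{s,p}$ if $0<\frac dp-s<d-\delta$. Moreover, $\Omega_\pm$ are bounded on $L^p$ if and only if $p<p_\nu$.*

Call $(q,p,s)$ *admissible* if
$$2\le q\le\infty,\quad 2\le p<\infty,\quad \frac2q\le(d-1)\Big(\frac12-\frac1p\Big),\quad s=\frac d2-\frac dp-\frac1q .$$

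**Theorem 2.**

*(a) If $2\le p<p_\nu$ and $s=(d+1)(\frac12-\frac1p)$, then*
$$\|e^{-itD_\nu}f\|_p\lesssim|t|^{-(d-1)(\frac12-\frac1p)}\|f\|_{\dot H^{s,p'}}.$$

*(b) If $(q,p,s)$ and $(q_1,p_1,s_1)$ are admissible and $p,p_1<p_\nu$, then the solution of $i\partial_tu=D_\nu u+\mathcal F$, $u(0)=f$, satisfies*
$$\|u\|_{L^q(\mathbb R;L^p)}\lesssim\|f\|_{\dot H^s}+\|\mathcal F\|_{L^{q_1'}(\mathbb R;\dot H^{s+s_1,p_1'})}.$$

*(c) If $p_\nu\le p<\infty$, then (a) fails, and (b) fails even with $\mathcal F=0$.*

*(d) If $\delta<\frac dp-s\le\frac dp<d-\delta$, then $\||D_\nu|^sf\|_p\asymp\|f\|_{\dot H^{s,p}}$ on $\operatorname{Dom}|D_\nu|^s$. Also $\operatorname{Dom}|D_\nu|^s=H^s$ for $0\le s<\gamma_0+\frac12$.*

Cases of (d) with $p=2$ and $s\le1$ were known; see [7, §2].

**Theorem 3.** *Let $H=D_\nu+m\beta$ and $m_*>m>0$. Suppose that $0\le\theta\le1$, $2\le q\le\infty$, $2\le p<p_\nu$, and*
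$$\frac2q=(d-1+\theta)\Big(\frac12-\frac1p\Big),\qquad s=\frac{d+1+\theta}2\Big(\frac12-\frac1p\Big).$$
*Then*
$$\|e^{-itH}\mathbf 1_{\{|H|\ge m_*\}}f\|_{L^q(\mathbb R;L^p)}\lesssim\|f\|_{H^s}.$$
*On bounded time intervals the spectral projection can be omitted.*

These are the free Klein–Gordon exponents, and both signs of charge and energy are allowed. I do not prove global estimates at the thresholds $\pm m$, so Theorem 3 does not contain the low-energy part of [5].

### Method

The key idea comes from Fanelli, Su, Wang, Zhang and Zheng [9], who build on [14]. In each angular channel one composes the perturbed eigenfunction transform with the free one. Scaling makes the result a Mellin multiplier, and the channels are summed by a multiplier theorem on the sphere. Further developments appear in [6, 19]. As in [19], we use a joint multiplier theorem in the Mellin and angular variables.

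In [9] the symbols are quotients of Gamma functions. Here they are hypergeometric. The main new step, Proposition 5, bounds them uniformly for complex values of both variables.

## 2. Partial waves and Mellin multipliers

Write $x=r\omega$ and
$$\mathcal J=-i\alpha\cdot\omega,\qquad K=\sum_{j<l}\alpha_j\alpha_l(x_j\partial_l-x_l\partial_j)-\kappa_0 .$$
We use the standard separation of variables; see [17, §4.6] and, for general $d$, [8]. The operator $K$ is self-adjoint on $L^2(S^{d-1};\mathbb C^N)$ with spectrum $\pm(\kappa_0+\mathbb N_0)$, and
$$K\mathcal J=-\mathcal JK,\qquad (K+\tfrac12)^2=-\Delta_S+\tfrac{(d-2)^2}4,\qquad D_0=\mathcal J\Big(\partial_r+\frac{\kappa_0+K}r\Big).$$

Choose an orthonormal eigenbasis $\{Y\}$ of the positive spectral subspace of $K$, with $KY=\kappa Y$. As $\beta$ commutes with $K$, we may also require $\beta Y=\pm Y$. For a family $u=(u_Y)$ of functions of $r$, put
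$$[u]=r^{-\kappa_0}\sum_Yu_Y(r)Y(\omega).$$
Every $f\in L^2$ is uniquely of the form $[u_1]+\mathcal J[u_2]$. On the *channel* $(u_{1,Y},u_{2,Y})\in L^2(\mathbb R_+;\mathbb C^2)$, the operator $D_\nu$ acts as
$$\mathsf h_\nu=\begin{pmatrix}-\nu/r&-\partial_r+\kappa/r\\ \partial_r+\kappa/r&-\nu/r\end{pmatrix},$$
and $m\beta$ acts as $\operatorname{diag}(m',-m')$ with $m'=\pm m$. Set
$$\gamma=\sqrt{\kappa^2-\nu^2},\qquad b=\gamma+1 .$$
If $\gamma\ge\frac12$, then $\mathsf h_\nu$ is self-adjoint on its maximal domain. If $\gamma<\frac12$, the distinguished realization is selected by the zero-energy solution $r^\gamma(\nu,\kappa+\gamma)$, that is, by the boundary condition
$$\lim_{r\to0}r^\gamma\big((\kappa+\gamma)u_1-\nu u_2\big)=0.\tag{1}$$

Let $j_\lambda(\rho)=\sqrt\rho J_\lambda(\rho)$. The Hankel transform $\mathcal H_\lambda a(r)=\int_0^\infty j_\lambda(kr)a(k)\,dk$ is a unitary involution of $L^2(\mathbb R_+)$. It diagonalizes $|\nabla|$, with $\lambda=\kappa+\frac12$ for $u_1$ and $\lambda=\kappa-\frac12$ for $u_2$.

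Let $\mathscr D$ consist of the functions with finitely many channels whose Hankel transforms lie in $C_c^\infty(0,\infty)$. These are Schwartz functions, and they are dense in $L^2\cap\dot H^{s,p}$ for $1<p<\infty$.

Write $\tilde a(z)=\int_0^\infty a(k)k^{z-1}dk$ for the Mellin transform. The classical formulas are
$$\tilde j_\lambda(z)=2^{z-\frac12}\frac{\Gamma\big(\frac{\lambda+1/2+z}2\big)}{\Gamma\big(\frac{\lambda+3/2-z}2\big)}=\frac1{\tilde j_\lambda(1-z)},\qquad \widetilde{\mathcal H_\lambda a}(z)=\tilde j_\lambda(z)\,\tilde a(1-z),\tag{2}$$
the last for $a\in C_c^\infty(0,\infty)$ and $\operatorname{Re}z>-\lambda-\frac12$.

We call $M(z,\kappa)$ a *symbol on the line $\sigma$* if $M(\sigma-i\tau,\kappa)$, defined for $\tau\in\mathbb R$ and $\kappa\in\kappa_0+\mathbb N_0$, extends to a smooth function on $\mathbb R^2$ with
$$|\partial_\tau^j\partial_\kappa^lM|\le C_{jl}\langle\tau\rangle^{-j}\langle\kappa\rangle^{-l}\qquad(j,l\ge0).$$
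Define
$$(T_Mu)_Y(r)=\frac1{2\pi i}\int_{\operatorname{Re}z=\sigma}r^{-z}M(z,\kappa)\tilde u_Y(z)\,dz,\qquad \sigma_p=\frac dp-\kappa_0 .$$

**Lemma 4.** *Let $1<p<\infty$.*

*(i) If $a$ is a symbol of order $0$ on $\mathbb R$, then $a(K)$ is bounded on $L^p$. In particular, $\|[u_1]+\mathcal J[u_2]\|_p\asymp\|[u_1]\|_p+\|[u_2]\|_p$.*

*(ii) If $M$ is a symbol on the line $\sigma$, then $\||x|^{\sigma-\sigma_p}[T_Mu]\|_p\lesssim\||x|^{\sigma-\sigma_p}[u]\|_p$.*

*The bounds depend on finitely many symbol seminorms.*

This is a standard Marcinkiewicz-type statement (compare [18]). We include a proof.

*Proof.* (i) Let $\Lambda=|K+\frac12|$, a scalar function of $\Delta_S$. Write $a(x-\frac12)=a_0(x)+x\langle x\rangle^{-1}a_1(x)$ with even symbols $a_0,a_1$ of order $0$. The operators $a_0(\Lambda)$ and $a_1(\Lambda)$ are bounded by the multiplier theorem on the sphere [1], [16, Theorem 5.3.1]. The operator $(K+\frac12)\langle\Lambda\rangle^{-1}$ is pseudodifferential of order $0$, hence bounded. For the norm equivalence, apply this to $\mathbf 1_{K>0}$ and note that $\mathcal J$ is pointwise unitary.

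(ii) After setting $r=e^y$ and multiplying by $r^\sigma$, we must bound $M(-i\partial_y,K)$ on $L^p(\mathbb R\times S^{d-1})$, where $M$ is regarded as a function of $(\tau,\kappa)$.

Take real inhomogeneous dyadic cutoffs $\varphi_j$, $j\geq0$, supported in $|x|\le2^{j+1}$, with $\sum\varphi_j^3=1$. Put $\varphi_{j,n}(x)=e^{in2^{-j}x}\varphi_j(x)$. Expanding $M\varphi_j(\tau)\varphi_l(\kappa)$ in a Fourier series gives
$$M=\sum_{n\in\mathbb Z^2}\sum_{j,l}c_{jln}\,\varphi_{j,n_1}(\tau)\varphi_{l,n_2}(\kappa)\,\varphi_j(\tau)\varphi_l(\kappa),\qquad|c_{jln}|\le C_A\langle n\rangle^{-A}$$
for every $A$. Any sum $\sum_j\pm\varphi_{j,n_1}$ is a symbol whose seminorms grow polynomially in $n_1$. By Mikhlin's theorem, part (i), and Khintchine's inequality in two indices, the square functions
$$Q_nv=\Big(\sum_{j,l}|\varphi_{j,n_1}(-i\partial_y)\varphi_{l,n_2}(K)v|^2\Big)^{1/2}$$
satisfy $\|Q_nv\|_p\lesssim\langle n\rangle^C\|v\|_p$. Therefore
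$$|\langle Mv,w\rangle|\lesssim\sum_n\langle n\rangle^{-A}\|Q_nv\|_p\|Q_0w\|_{p'}\lesssim\|v\|_p\|w\|_{p'}.\qquad\square$$

## 3. Mellin transforms of Coulomb functions

For $b=\gamma+1\ge1$ and $|\operatorname{Im}\eta|\le\frac1{10}$, define
$$R(\rho)=\frac{e^{\pi\eta/2}(\rho/2)^b}{\Gamma_\eta(b)}\int_{-1}^1e^{i\rho t}(1+t)^{\gamma+i\eta}(1-t)^{\gamma-i\eta}dt,\qquad V=R'+\frac\gamma\rho R.\tag{3}$$
Here $\Gamma_\eta(b)=\sqrt{\Gamma(b+i\eta)\Gamma(b-i\eta)}$ is the holomorphic root that is positive for real parameters. The letter $X$, or $X_\eta$, stands for either $R$ or $V$.

For real $\eta$, $R$ is the regular Coulomb wave function, and it is real. Integration by parts in (3) gives
$$R''+\Big(1+\frac{2\eta}\rho-\frac{\gamma(\gamma+1)}{\rho^2}\Big)R=0.$$
Thus $Z=V+iR$ satisfies
$$\rho Z'=i(\rho+\eta)Z+(\gamma-i\eta)\bar Z.\tag{4}$$
The function $\rho^{-\gamma}Z$ is entire and nonzero at $0$. The endpoint contributions in (3) give, as $\rho\to\infty$,
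$$Z=e^{i\Theta}+O(\rho^{-1}),\qquad\Theta=\rho+\eta\log2\rho-\tfrac\pi2\gamma+\arg\Gamma(b-i\eta).\tag{5}$$
If $\eta=0$ and $\gamma=\kappa$, then $R=\sqrt{\pi/2}\,j_{\kappa+1/2}$ and $V=\sqrt{\pi/2}\,j_{\kappa-1/2}$.

Now allow complex $\eta$ again. Let $g(x)=\int_0^x\operatorname{sech}u\,du$. This function is bounded and holomorphic for $|\operatorname{Im}x|\le1$, maps $\mathbb R$ onto $(-\frac\pi2,\frac\pi2)$, and satisfies
$$e^{\pm ig(x)}\cosh x=1\pm i\sinh x.\tag{6}$$
Deform the contour in (3) to the upper unit semicircle $t=ie^{-ig(x)}$, $x\in\mathbb R$. There
$$1-t^2=2e^{-ig}\operatorname{sech}x,\qquad\frac{1+t}{1-t}=ie^x,\qquad dt=e^{-ig}\operatorname{sech}x\,dx.$$
Hence
$$R(\rho)=\frac1{2\Gamma_\eta(b)}\int_{\mathbb R}(\rho e^{-ig})^b\exp(-\rho e^{-ig})\,e^{i\eta x}\operatorname{sech}^bx\,dx .$$
Since $\cos g=\operatorname{sech}x$, Fubini's theorem applies for $-b<\operatorname{Re}z<-|\operatorname{Im}\eta|$ and gives
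$$\tilde R(z)=\frac{\Gamma(b+z)}{2\Gamma_\eta(b)}\int_{\mathbb R}e^{izg(x)+i\eta x}\operatorname{sech}^bx\,dx.\tag{7}$$

We use (7) to continue $\tilde R$ in $z$ and in $b$, and we define
$$\tilde V(z)=(b-z)\tilde R(z-1).$$
For real $b$, the function $\tilde R$ is holomorphic in $\operatorname{Re}z>-b$. It grows polynomially on vertical strips, by Stirling's formula and $|g|<\pi/2$. For $a\in C_c^\infty(0,\infty)$ and $\sigma>-\gamma$,
$$\int_0^\infty X(kr)a(k)\,dk=\frac1{2\pi i}\int_{\operatorname{Re}z=\sigma}r^{-z}\tilde X(z)\tilde a(1-z)\,dz.\tag{8}$$
For $X=R$ this is Mellin inversion followed by a contour shift, and it holds for all $\sigma>-b$. For $X=V$, apply $\partial_r+\gamma/r$ to the formula for $R$ with $a(k)/k$ in place of $a$.

Fix $\varepsilon_0=1/100$ and consider complex $(\tau,b)$ with
$$|b|\ge1,\qquad|\arg b|<\varepsilon_0,\qquad|\operatorname{Im}\tau|<\varepsilon_0(1+|\tau|).\tag{9}$$
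Put $L=|b|+|\tau|$, $x_0=\operatorname{arsinh}(\tau/b)$ (principal branch), and $y_0=\operatorname{Re}x_0$.

**Proposition 5.** *Let $\sigma,\sigma',\lambda-b,\eta$ range over bounded subsets of $\mathbb C$, with $|\operatorname{Im}\eta|\le\frac1{10}$. There are $C,L_0$ such that, under (9) and for $L\ge L_0$,*
$$\left|\frac{\tilde X(\sigma'-i\tau)}{\tilde j_\lambda(\sigma-i\tau)}\right|\le C\,L^{\operatorname{Re}(\sigma'-\sigma)}e^{-y_0\operatorname{Im}\eta}.$$
*Moreover, $e^{|y_0|}\asymp L/|b|$.*

*Proof.* **Location of $x_0$.** The inequalities $|\sinh y_0|\le|\sinh x_0|\le\cosh y_0$ give the last assertion. By (9),
$$\cosh y_0\,|\sin\operatorname{Im}x_0|=|\operatorname{Im}(\tau/b)|\le\varepsilon_0(1+2|\tau/b|)\le3\varepsilon_0\cosh y_0 .$$
Thus $|\operatorname{Im}x_0|\le4\varepsilon_0$.

**The integral.** At $z=\sigma'-i\tau$, the integral in (7) is
$$I=\int e^{\psi(x)}e^{i\sigma'g(x)+i\eta x}dx,\qquad\psi=\tau g-b\log\cosh .$$
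The integrand decays exponentially, so we may move the contour to $x_0+\mathbb R$. For real $u$,
$$\psi'(x_0+u)=b\,\frac{\sinh x_0-\sinh(x_0+u)}{\cosh(x_0+u)}=-2b\sinh\frac u2\cdot\frac{\cosh(x_0+u/2)}{\cosh(x_0+u)} .$$
For real $y,v$ with $|v|<\pi/2$,
$$|\arg\cosh(y+iv)|\le|v|,\qquad\cos v\cosh y\le|\cosh(y+iv)|\le\cosh y.$$
So $b\cosh(x_0+u/2)/\cosh(x_0+u)$ has argument at most $9\varepsilon_0$ in absolute value, and modulus at least $|b|\cos(4\varepsilon_0)e^{-|u|/2}$. It follows that
$$\operatorname{sgn}(u)\operatorname{Re}\psi'(x_0+u)\le-\tfrac12|b|(1-e^{-|u|}).$$
Integrating this inequality, we obtain
$$|I|\lesssim|e^{\psi(x_0)}|e^{-y_0\operatorname{Im}\eta}\int_{\mathbb R}e^{-\frac{|b|}2(|u|-1+e^{-|u|})+\frac{|u|}{10}}du\lesssim|b|^{-1/2}|e^{\psi(x_0)}|e^{-y_0\operatorname{Im}\eta}.\tag{10}$$

**The critical value.** Let $b_\pm=b\pm i\tau$. By (6),
$$\log b_\pm=\log b+\log\cosh x_0\pm ig(x_0).$$
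The right side has imaginary part less than $3\pi/4$ in absolute value, so these are principal logarithms. Also $|b_\pm|\asymp L$. Multiplying by $b_\pm/2$ and adding gives
$$e^{\psi(x_0)}=b^b\,b_+^{-b_+/2}\,b_-^{-b_-/2}.\tag{11}$$

**Comparison.** For $c$ bounded, $|\arg w|\le3\pi/4$ and $|w|$ large, Stirling's formula gives
$$|\Gamma(w+c)|\asymp|w^we^{-w}|\,|w|^{\operatorname{Re}c-1/2}.$$
Together with compactness for bounded $b$, it gives $|\Gamma_\eta(b)|\asymp|b^be^{-b}||b|^{-1/2}$ throughout (9).

Put $B=|b_-^{b_-/2}b_+^{-b_+/2}e^{i\tau}|$. Apply Stirling's formula to $\Gamma(b+z)=\Gamma(b_-+\sigma')$ and use (10) and (11). This yields
$$|\tilde R(\sigma'-i\tau)|\lesssim B\,L^{\operatorname{Re}\sigma'-1/2}e^{-y_0\operatorname{Im}\eta}.$$
The same bound holds for $\tilde V$, because $|b-z|\lesssim L$.

The arguments of the Gamma functions in (2) are $b_\mp/2+O(1)$. Hence
$$|\tilde j_\lambda(\sigma-i\tau)|\asymp\big|2^{-i\tau}(b_-/2)^{b_-/2}(b_+/2)^{-b_+/2}e^{i\tau}\big|\,L^{\operatorname{Re}\sigma-1/2}=B\,L^{\operatorname{Re}\sigma-1/2}.$$
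Dividing completes the proof. $\square$

**Corollary 6.** *Let $\eta$ be real, $b=1+\sqrt{\kappa^2-\nu^2}$, and $\lambda,\lambda'\in\{\kappa\pm\frac12\}$. Then $\tilde X/\tilde j_\lambda$ is a symbol on every line $\sigma\in(-\gamma_0,\kappa_0+1)$. Also $\tilde j_{\lambda'}/\tilde j_\lambda$ is a symbol on every line $\sigma\in(-\kappa_0,\kappa_0+1)$.*

*Proof.* For large complex $\kappa$ with $|\arg\kappa|<\varepsilon_0/2$, the function $b=\kappa+O(1)$ is holomorphic and satisfies (9). By Proposition 5, the quotient is bounded and holomorphic for these $\kappa$ and all $\tau$ in (9). Cauchy's estimates on polydiscs of radii $c\langle\tau\rangle$ and $c\kappa$ give the symbol bounds for large real $\kappa$.

For each of the finitely many remaining $\kappa$, the same argument in $\tau$ alone applies for large $|\tau|$. For bounded $\tau$ it suffices to note that the quotient has no poles in $-\gamma<\operatorname{Re}z<\kappa+1$. Cutoffs in $\kappa$ then give the extension to $\mathbb R^2$.

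The second statement is the same argument with $\nu=\eta=0$. $\square$

## 4. The intertwining operator

The $L^2$ theory in this section is essentially known [3, 8]. We derive the form that we need.

### Eigenfunctions

For later use we include a mass $m'\in\mathbb R$. Given $k>0$, put
$$E=\sqrt{k^2+m'^2},\qquad\sinh\mu=m'/k,\qquad\eta=\nu\cosh\mu .$$
The real vector $(e^{\mu/2}F(kr),e^{-\mu/2}G(kr))$ solves the channel equation at energy $E$ exactly when
$$F'+\frac\kappa\rho F=\Big(1+\frac{\nu e^{-\mu}}\rho\Big)G,\qquad G'-\frac\kappa\rho G=-\Big(1+\frac{\nu e^{\mu}}\rho\Big)F.$$
For $w=G+iF$ this reads $\rho w'=i(\rho+\eta)w+(\kappa-i\nu\sinh\mu)\bar w$. By (4), a solution is
$$G+iF=e^{i\vartheta}(V+iR),\qquad e^{2i\vartheta}=\frac{\kappa-i\nu\sinh\mu}{\gamma-i\eta}.\tag{12}$$
The last quotient has modulus one. The solution is $r^\gamma$ times an entire function. Its leading coefficient satisfies $(\kappa+\gamma)u_1=\nu u_2$ by the equation, so (1) holds, including when $\gamma=0$.

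### The massless transform

Let $m'=0$, so that $\eta=\nu$. Take $\vartheta=\frac12\arcsin(\nu/\kappa)$, and denote the solution (12) by $(F^\nu,G^\nu)$. For real $E\ne0$ and $\varsigma=\operatorname{sgn}E$, set
$$\phi_\nu(r,E)=\frac1{\sqrt\pi}\begin{pmatrix}F^{\varsigma\nu}(|E|r)\\ \varsigma\,G^{\varsigma\nu}(|E|r)\end{pmatrix},\qquad\Phi_\nu a=\int_{\mathbb R}\phi_\nu(\cdot,E)a(E)\,dE .$$
Then $\mathsf h_\nu\phi_\nu=E\phi_\nu$. By (5),
$$\phi_\nu(r,E)=\frac1{2\sqrt\pi}\sum_\pm\binom{\mp i}{1}r^{\pm i\nu}e^{\pm iEr}c^\nu_\pm(E)+e_\varsigma(|E|r),\tag{13}$$
where $e_\varsigma\in L^2(\mathbb R_+;\mathbb C^2)$ and
$$c_\pm^\nu(E)=\varsigma|2E|^{\pm i\nu}e^{\pm i\varsigma\Delta_\kappa(\varsigma\nu)},\qquad\Delta_\kappa(\nu)=\tfrac12\arcsin\tfrac\nu\kappa-\tfrac\pi2\gamma+\arg\Gamma(b-i\nu).$$

Let $a\in C_c^\infty(\mathbb R\setminus\{0\})$. By (13) and Plancherel's theorem, $\|\Phi_\nu a\|_2\le C\|a\|_2$, with $C$ depending on the support. Also $\Phi_\nu a\in\operatorname{Dom}\mathsf h_\nu$ and $\mathsf h_\nu\Phi_\nu a=\Phi_\nu(Ea)$. Therefore
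$$e^{-it\mathsf h_\nu}\Phi_\nu a=\Phi_\nu(e^{-itE}a).$$

Let $t\to\pm\infty$. The contribution of $e_\varsigma$ tends to $0$ in $L^2$ by the vector-valued Riemann–Lebesgue lemma. One of the two main terms is translated out of $\mathbb R_+$. In the other, dominated convergence in the variable $r-|t|$ lets us replace $r^{\pm i\nu}$ by $|t|^{\pm i\nu}$. Thus
$$e^{-it\mathsf h_\nu}\Phi_\nu a=\frac{|t|^{\pm i\nu}}{2\sqrt\pi}\binom{\mp i}1\int e^{\pm iE(r-|t|)}c^\nu_\pm(E)a(E)\,dE+o_{L^2}(1).\tag{14}$$
Taking norms shows that $\Phi_\nu$ is an isometry.

The free transform $\Phi_0$ is unitary, with
$$\Phi_0^*(u_1,u_2)(\varsigma k)=2^{-1/2}\big(\mathcal H_{\kappa+1/2}u_1+\varsigma\mathcal H_{\kappa-1/2}u_2\big)(k).\tag{15}$$
The isometry $\Phi_\nu\Phi_0^*$ commutes with dilations. Under the Mellin transform it is therefore multiplication by a $2\times2$ matrix function. That matrix is isometric almost everywhere, hence unitary. Consequently
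$$W=\bigoplus_Y\Phi_\nu\Phi_0^*\quad\text{is unitary, and}\quad D_\nu=WD_0W^*.$$

Let $P_\varsigma=\frac12(1+\varsigma D_0/|\nabla|)$. Comparing (14) for the couplings $\nu$ and $0$ shows that $\Omega_\pm$ exist and that
$$\Omega_\pm=WS_\pm,\qquad S_\pm=(2|\nabla|)^{\mp i\nu}\sum_{\varsigma=\pm1}P_\varsigma\,e^{\mp i\varsigma(\Delta_{|K|}(\varsigma\nu)-\Delta_{|K|}(0))}.\tag{16}$$

## 5. Proofs of Theorems 1 and 2

### Boundedness

For large $\kappa$ in a sector, $\Delta_\kappa(\nu)-\Delta_\kappa(0)$ extends holomorphically and equals $-\nu\log\kappa+O(1)$. By Cauchy's estimates, the exponentials in (16) and their inverses are symbols of order $0$ in $K$. They commute with $D_0$. Lemma 4(i) and Mikhlin's theorem show that $S_\pm$ and their inverses are bounded on every $\dot H^{s,p}$. It remains to treat $W$.

By (12) and (15), each matrix entry of $\Phi_\nu\Phi_0^*$ is a finite sum of operators
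$$\mathcal H_\lambda a\longmapsto\int_0^\infty X_{\pm\nu}(kr)a(k)\,dk .$$
Their coefficients are constant multiples of $\cos\vartheta$ and $\sin\vartheta$, which are symbols in $\kappa$.

Let $\lambda'$ be the Hankel order of the output component. Take $u=\mathcal H_\lambda a$ and $v=\mathcal H_{\lambda'}c$ with $a,c\in C_c^\infty(0,\infty)$. The hypothesis $\delta<\frac dp-s<d$ says exactly that
$$-\gamma_0<\sigma_p-s<\kappa_0+1.$$
Apply (8) on the line $\sigma_p-s$, then use (2) and shift $z$ by $s$:
$$\begin{aligned}\int_0^\infty\Big(\int_0^\infty X(kr)k^{-s}a(k)\,dk\Big)\mathcal H_{\lambda'}(k^sc)(r)\,dr&=\frac1{2\pi i}\int_{\operatorname{Re}z=\sigma_p}\frac{\tilde X(z-s)}{\tilde j_{\lambda'}(z-s)}\tilde a(1-z)\tilde c(z)\,dz\\&=\int_0^\infty(T_Mu)\,v\,dr,\end{aligned}$$
where
$$M(z,\kappa)=\frac{\tilde X(z-s)}{\tilde j_{\lambda'}(z-s)}\cdot\frac{\tilde j_{\lambda'}(z)}{\tilde j_\lambda(z)} .$$
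Since $1<p<\infty$, we have $-\kappa_0<\sigma_p<\kappa_0+1$. By Corollary 6, $M$ is a symbol on the line $\sigma_p$. Summing over channels and applying Lemma 4 gives
$$|\langle W|\nabla|^{-s}f_1,|\nabla|^sf_2\rangle|\lesssim\|f_1\|_p\|f_2\|_{p'}\qquad(f_1,f_2\in\mathscr D).$$
This proves the bound for $W$. The bound for $W^*$ is its dual.

### Parts (a), (b) and (d)

The free flow is $e^{-itD_0}=\sum_\varsigma P_\varsigma e^{-i\varsigma t|\nabla|}$. For this flow, (a) and (b) with any finite $p,p_1$ are the classical half-wave estimates [2, 10, 12].

Write $e^{-itD_\nu}=We^{-itD_0}W^*$, and conjugate Duhamel's formula in the same way. The operator $W$ is bounded on $L^p$ because $p<p_\nu$. The operator $W^*$ is bounded on the data spaces, because the following numbers lie in $(0,d-\delta)$:

- for (a), $\frac d{p'}-s=\kappa_0+\frac1p$, while $d-\delta=\kappa_0+1+\gamma_0$;
- for $f$ in (b), $\frac d2-s$, since $0\le s<\frac d2$;
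- for $\mathcal F$ in (b), $\frac d{p_1'}-s-s_1=\frac d2+\frac1{q_1}-s$, which is positive and at most $\frac d{p_1'}<d-\delta$.

This proves (a) and (b).

Under the hypotheses of (d), both $W$ and $W^*$ are bounded on $L^p$ and on $\dot H^{s,p}$. So (d) follows from $|D_\nu|^s=W|\nabla|^sW^*$ and $\frac d2-\delta=\gamma_0+\frac12$.

### Sharpness

Let $p\ge p_\nu$, and work in one channel with $\kappa=\kappa_0$. If $a\in L^2$ has compact support in one of the open half-lines, then
$$\Phi_\nu a(r)=r^{\gamma_0}\Big(v_0\int|E|^{\gamma_0}a(E)\,dE+O(r)\Big),\qquad v_0\in\mathbb C^2\setminus\{0\}.$$
If the integral is nonzero, the corresponding spinor has $L^2(S^{d-1})$ norm $\asymp r^{-\delta}$ as $r\to0$. It is therefore not in $L^p$.

First take $0\le a\in C_c^\infty(0,\infty)$, $a\ne0$, and let $f_0\in\mathscr D$ correspond to $\Phi_0a$. Then $Wf_0\notin L^p$, which completes the proof of Theorem 1.

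With $s$ as in (a), we have $Wf_0\in\dot H^{s,p'}$, because $\delta<\kappa_0+\frac1p<d$. But $e^{-itD_\nu}Wf_0\notin L^p$ for small $t$. So (a) fails.

Finally, let $f\in L^2$ have any nonzero component $\Phi_\nu a$ in this channel; $f$ may be taken in $\mathscr D$. If $e^{-itD_\nu}f\in L^q_tL^p_x$, then integration against a Schwartz function of $t$ gives $\varphi(D_\nu)f\in L^p$ for every $\varphi\in C_c^\infty$. Choosing $\varphi$ supported in an open half-line with $\int|E|^{\gamma_0}\varphi a\ne0$ gives a contradiction. This proves (c). $\square$

**Remark.** On the subspace $|K|>\kappa_0$, the boundedness proof works with $\gamma_0$ replaced by $\sqrt{(\kappa_0+1)^2-\nu^2}$. This exceeds $\kappa_0$ when $d\le5$. In these dimensions, (a) and (b) hold on that subspace for all finite $p,p_1$.

## 6. Proof of Theorem 3

With a mass, $\eta$ depends on $k$, and the long-range phase $r^{\pm i\eta(k)}$ couples position and frequency. We separate the two on each annulus
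$$A_n=\{e^n\le|x|<e^{n+1}\},\qquad n\in\mathbb Z .$$
Put
$$k_0=\sqrt{m_*^2-m^2},\qquad E(k)=\sqrt{k^2+m^2},\qquad\eta(k)=\nu E(k)/k.$$
Fix $0<\varepsilon\le\frac1{10}$ with $\sigma_p-2\varepsilon>-\gamma_0$ and $\varepsilon p<d$. Let $w_n(x)=e^{-\varepsilon|\log|x|-n|}$.

### A modulated free estimate

**Lemma 7.** *If $\hat v$ is supported in $|\xi|\ge k_0$, then, with the exponents of Theorem 3,*
$$\big\|w_n\,e^{\pm in\eta(|\nabla|)}e^{-itE(|\nabla|)}v\big\|_{L^q_t\ell^p_nL^p_x}\lesssim\|v\|_{H^s}.$$

*Proof.* The sign can be absorbed into $\nu$. The $w_n^p$ are dilates of one Muckenhoupt weight for the exponent $p$. By the weighted Littlewood–Paley inequality [13] and Minkowski's inequality, it suffices to treat $|\xi|\asymp e^j\gtrsim k_0$, uniformly in $j$.

Rescale to unit frequency, and put
$$m_j=me^{-j}\lesssim1,\qquad E_j(k)=\sqrt{k^2+m_j^2},\qquad\eta_j(k)=\nu\big(E_j(k)/k-1\big).$$
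The constant phases $e^{in\nu}$ do not affect the norm. We have $w_n\lesssim\sum_le^{-\varepsilon|l|}\mathbf 1_{A_{n+l}}$. Shifting the index $n$, by $l$ or by $j$, only applies a unitary Fourier multiplier to $v$. It therefore suffices to prove, for real $\varphi\in C_c^\infty(0,\infty)$, that
$$\Big\|\sum_n\mathbf 1_{A_n}e^{in\eta_j(|\nabla|)}e^{-itE_j(|\nabla|)}\varphi(|\nabla|)v\Big\|_{L^q_tL^p_x}\lesssim m_j^{-\theta(\frac12-\frac1p)}\|v\|_2.\tag{17}$$
Indeed, undoing the scaling multiplies the right side by $e^{j(d/2-d/p-1/q)}$, for a total factor $\asymp e^{js}$.

Let $U(t)$ be the part of the operator in (17) with $n\ge0$. For $x\in A_n$, $y\in A_{n'}$ and $T=t-t'$, the kernel of $U(t)U(t')^*$ is a constant times
$$\mathcal K=\int e^{i(x-y)\cdot\xi-iTE_j(|\xi|)+i(n-n')\eta_j(|\xi|)}\varphi(|\xi|)^2d\xi .$$
Since $|x|,|y|\ge1$,
$$|n-n'|\le1+\log(1+|x-y|).\tag{18}$$
Near $\operatorname{supp}\varphi$ we have $c\le E_j'\le1$ and $E_j''\asymp m_j^2$, and all derivatives of $\eta_j$ are $O(m_j^2)$.

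If $|x-y|\ge2|T|$, integration by parts and (18) give $|\mathcal K|\le C_A\langle x-y\rangle^{-A}$ for every $A$. Taking $T=0$ and using Schur's test shows that $U(t)$ is uniformly bounded on $L^2$.

Suppose that $|x-y|\le2|T|$ and $|T|$ is large. By (18), $(n-n')/T$ is small. The phase $\Psi=E_j-\frac{n-n'}T\eta_j$ then has bounded derivatives, with $\Psi'\asymp1$ and $\Psi''\asymp m_j^2$.

- If $|x-y|\ll|T|$, integration by parts gives rapid decay in $T$.
- If $|x-y|\asymp|T|$, write the Fourier transform of surface measure on $S^{d-1}$ as $\sum_\pm e^{\pm i\rho}a_\pm(\rho)$, with symbols $a_\pm$ of order $-\frac{d-1}2$. Van der Corput's second derivative test in $|\xi|$ gives $|\mathcal K|\lesssim|T|^{-\frac{d-1}2}\min\{1,(m_j^2|T|)^{-1/2}\}$.

For bounded $T$ we use $|\mathcal K|\lesssim1$. In all cases,
$$|\mathcal K|\lesssim m_j^{-\theta}|T|^{-(d-1+\theta)/2}.$$
The Keel–Tao theorem [12, Theorem 1.2], after rescaling time, turns this bound and the $L^2$ bound into (17) for the terms $n\ge0$.

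The same argument without annuli or modulations gives this bound for $e^{-itE_j(|\nabla|)}\varphi(|\nabla|)$. For $h$ of unit frequency, Bernstein's inequality gives $\|\mathbf 1_{A_n}h\|_p\lesssim e^{nd/p}\|h\|_p$. So the terms $n<0$ can be summed by the triangle inequality. $\square$

### Reduction to a scalar estimate

We first note that
$$\operatorname{Dom}|H|^{s'}=H^{s'}\qquad(0\le s'<\gamma_0+\tfrac12),\tag{19}$$
with equivalent norms. For $s'\le1$ this follows from $\operatorname{Dom}H=\operatorname{Dom}D_\nu$, interpolation, and Theorem 2(d). For $s'>1$ it follows by induction: if $f\in H^{s'-1}\cap\operatorname{Dom}H$, then $Hf\in H^{s'-1}$ exactly when $D_\nu f\in H^{s'-1}$.

Now $s\le\frac d2-\frac dp<\gamma_0+\frac12$. By (19) and Sobolev embedding, $\mathbf 1_{\{|H|<m_*\}}$ maps $L^2$ to $L^p$. The local statement of Theorem 3 therefore follows from the global one. Since $-H$ has the same form as $H$, with $(-\alpha,-\beta,-\nu)$, we need only consider positive energies.

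In each channel, with $F,G$ from (12), the map
$$a\longmapsto\int_0^\infty\binom{e^{\mu/2}F(kr)}{e^{-\mu/2}G(kr)}\frac{a(k)\,dk}{\sqrt{\pi\cosh\mu}}$$
is unitary from $L^2(\mathbb R_+)$ onto the spectral subspace of $(m,\infty)$, and it represents $H$ as multiplication by $E(k)$. This is the classical Weyl–Titchmarsh expansion for the Dirac–Coulomb continuum.

To check the normalization, recall that the Weyl solution at infinity is given by Whittaker functions and extends continuously to $E>m$. There it is proportional to a solution $\mathsf f\sim(e^{\mu/2},ie^{-\mu/2})e^{i(\Theta+\vartheta)}$. Our regular solution is $\operatorname{Im}\mathsf f$, and the Wronskian of $\operatorname{Re}\mathsf f$ and $\operatorname{Im}\mathsf f$ is $1$. Stone's formula gives the spectral density $\pi^{-1}\operatorname{Im}\mathsf f(r)\operatorname{Im}\mathsf f(r')^T\,dE$, and $dE=dk/\cosh\mu$.

By (12), each component of the eigenfunction is a combination of $R$ and $V$. The coefficients are smooth in $k$ and uniformly bounded in $k$ and $Y$, so they can be absorbed into $a$. By (19) and density, it suffices to show that
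$$u_Y(t,r)=\int X_{\eta(k)}(kr)e^{-itE(k)}a_Y(k)\,dk$$
satisfies
$$\|[u]\|_{L^q_tL^p_x}^2\lesssim\sum_Y\|\langle k\rangle^sa_Y\|_2^2\tag{20}$$
for finite families $a_Y\in C_c^\infty(k_0,\infty)$.

### Proof of (20)

Let $\mathcal C$ be a positively oriented rectangle in $|\operatorname{Im}\zeta|\le\varepsilon$ surrounding the closure of $\eta([k_0,\infty))$. Put $\lambda=\kappa+\frac12$ and
$$\chi_\pm(z)=\frac1{1+e^{\mp iz/b}},\qquad M_\pm^\zeta(z,\kappa)=b^{\pm i\zeta}\,\frac{(\chi_\pm\tilde X_\zeta)(z\mp i\zeta)}{\tilde j_\lambda(z)} .$$
Note that $\chi_++\chi_-=1$.

*We claim that $M^\zeta_\pm$ is a symbol on each line $\sigma$ with $|\sigma-\sigma_p|\le\varepsilon$, uniformly in $\zeta\in\mathcal C$.*

There are no poles in this strip. Indeed, $-\gamma_0<\operatorname{Re}(z\mp i\zeta)<1$, and the poles of $\chi_\pm$ are the odd multiples of $\pi b$.

In the region (9) with $L$ large,
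$$i(z\mp i\zeta)/b=\sinh x_0+O(1/|b|).$$
If the real part of this number lies in $[-1,1]$, then $|b|\asymp L$ is large, and its imaginary part also lies in $[-1,1]$. So the denominator of $\chi_\pm$ stays away from zero, and
$$|\chi_\pm(z\mp i\zeta)|\lesssim\min(1,e^{\pm y_0}).$$
Proposition 5, with $\sigma'=\sigma\mp i\zeta$ and $L/|b|\asymp e^{|y_0|}$, now gives
$$|M_\pm^\zeta|\lesssim e^{(\pm|y_0|-y_0)\operatorname{Im}\zeta}\min(1,e^{\pm y_0})\le1 .$$
The claim follows by Cauchy's estimates, as in Corollary 6.

Fix $t$ and $Y$, and write $a=e^{-itE}a_Y$. Cauchy's formula in the parameter $\eta$ and (8) give
$$u_Y=\frac1{2\pi i}\int_{\operatorname{Re}z=\sigma_p}r^{-z}\mathcal A(z)\,dz,\qquad\mathcal A(z)=\int\tilde X_{\eta(k)}(z)k^{-z}a(k)\,dk .$$
For any $n\in\mathbb Z$ and either sign, apply Cauchy's formula to $\zeta\mapsto\tilde X_\zeta(z)(e^nk/b)^{\pm i(\eta(k)-\zeta)}$. We obtain
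$$\mathcal A(z)=\frac1{2\pi i}\oint_{\mathcal C}(e^n/b)^{\mp i\zeta}\,\tilde X_\zeta(z)\,\widetilde{a^\pm_{n,\zeta}}(1-z\mp i\zeta)\,d\zeta,$$
where
$$a^\pm_{n,\zeta}(k)=\frac{(e^nk/b)^{\pm i\eta(k)}a(k)}{\zeta-\eta(k)}\in C_c^\infty(k_0,\infty).$$
Write $\mathcal A=\chi_+\mathcal A+\chi_-\mathcal A$, and use the matching sign in each term. All integrals converge absolutely. Replace $z$ by $z\mp i\zeta$ and move the line back to $\sigma_p$. For every $n$ this gives
$$[u](t)=\sum_\pm\frac1{2\pi i}\oint_{\mathcal C}(|x|e^{-n})^{\pm i\zeta}\;T^\zeta_\pm\Big(e^{\pm in\eta(|\nabla|)}e^{-itE(|\nabla|)}v^\pm_\zeta\Big)\,d\zeta.\tag{21}$$
Here $T^\zeta_\pm[h]=[T_{M^\zeta_\pm}h]$, and
$$v_\zeta^\pm=\Big[\mathcal H_\lambda\frac{(k/b)^{\pm i\eta(k)}a_Y}{\zeta-\eta(k)}\Big],\qquad\|v^\pm_\zeta\|_{H^s}^2\lesssim\sum_Y\|\langle k\rangle^sa_Y\|_2^2 .$$

Let $h$ be one of the functions to which $T^\zeta_\pm$ is applied in (21). Split it with a smooth radial cutoff at $|x|\asymp e^n$. By Cauchy's theorem, we may compute $T^\zeta_\pm$ on the line $\sigma_p+\varepsilon$ for the inner piece, and on the line $\sigma_p-\varepsilon$ for the outer piece. Lemma 4(ii) and the claim give
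$$\|\mathbf 1_{A_n}T^\zeta_\pm h\|_p\lesssim\|w_nh\|_p .$$
Use (21) on $A_n$, where $(|x|e^{-n})^{\pm i\zeta}$ is bounded. Take the $\ell^p$ norm in $n$ and then the $L^q$ norm in $t$. Lemma 7 yields (20), which proves Theorem 3. $\square$

**Remark.** In the massless case the long-range phase $r^{\pm i\nu}$ is independent of the frequency, which is why no such decomposition is needed for Theorem 1. By contrast, Hoshiya and Taira [11] show that modified wave operators of one-dimensional long-range Schrödinger operators can be unbounded on $L^p$ for $p\ne2$.
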